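\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathbf X}
\newcommand{\sn}{\mathsf n}
\newcommand{\st}{\mathsf s}
\newcommand{\se}{\mathsf e}

\begin{document}

\title[Global uniqueness of vortices]{Global uniqueness of vortices for 2D steady Euler flow in a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

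\begin{abstract}
We consider steady planar Euler flows whose stream function solves
\[
-\ep^2\Delta\psi=(\psi-\mu)_+^\gamma\ \text{ in }\Omega,\qquad \psi=0\ \text{ on }\p\Omega,
\]
where the circulation is given and the flux constant $\mu$ is unknown. For $0\le\gamma\le1$ we prove that the solution is unique in every bounded convex domain and at every scale $\ep$. This covers vortex patches ($\gamma=0$) and Temam's plasma problem ($\gamma=1$). No concentration, symmetry or boundary regularity is assumed, and the range of $\gamma$ is sharp. For $\gamma>1$ we obtain uniqueness for each given $\mu>0$. We also show that a compactly supported vortex always has a convex core, and we deduce nonlinear stability in $L^p$. The proof compares the stress potential of a solution with those of a family of solutions with prescribed boundary flux.
\end{abstract}

\maketitle
{\small{\bf Keywords:} Steady Euler equation; vortex patch; plasma problem; global uniqueness; nonlinear stability.}

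\section{Introduction and main results}

An ideal incompressible fluid in a bounded simply connected domain $\Omega\subset\R^2$ moves according to
\begin{equation}\label{euler}
\begin{cases}
\p_t\mathbf u+\mathbf u\cdot\nabla\mathbf u=-\nabla\Pi,\quad \nabla\cdot\mathbf u=0,&\text{in }\Omega,\\
\mathbf u\cdot\mathbf n=0,&\text{on }\p\Omega.
\end{cases}
\end{equation}
Let $\omega=\p_1u_2-\p_2u_1$ be the vorticity, and let $\G$ be the inverse of $-\Delta$ with zero Dirichlet data. Then $\mathbf u=(\p_2\psi,-\p_1\psi)$ with $\psi=\G\omega$, and \eqref{euler} becomes
\begin{equation}\label{vort}
\p_t\omega+\nabla^\perp\G\omega\cdot\nabla\omega=0 .
\end{equation}
A flow is steady if $\omega$ is a monotone function of $\psi$. We are interested in the power law
\begin{equation}\label{main}
\begin{cases}
-\ep^2\Delta\psi=(\psi-\mu)_+^\gamma,&\text{in }\Omega,\\
\psi=0,&\text{on }\p\Omega,\\
\ep^{-2}\int_\Omega(\psi-\mu)_+^\gamma\,dx=\kappa .
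\end{cases}
\end{equation}
Here $\ep,\kappa>0$ and $\gamma\ge0$ are given, $t_+^0$ means $\mathbf 1_{\{t>0\}}$, and the unknown is $(\psi,\mu)\in H^1_0(\Omega)\times\R$. We call a solution a \emph{vortex} if $\mu>0$. This means that its core $\{\psi>\mu\}$ is compactly contained in $\Omega$. The case $\gamma=0$ is the vortex patch problem of Turkington \cite{Tu}. The case $\gamma=1$ is the plasma problem of Temam \cite{Te1}, which was extended to other nonlinearities by Berestycki and Brezis \cite{BB}.

Uniqueness for \eqref{main} has been understood at the two ends of the range of scales. For small $\ep$, Cao, Yu and Zou \cite{CYZ} proved local uniqueness of vortices whose cores have diameter $O(\ep)$ and shrink to a non-degenerate critical point of the Kirchhoff--Routh function. The patch case had been treated in \cite{CGPY}. At the other end, uniqueness holds for $\gamma=1$ when $\ep^{-2}$ is below the second Dirichlet eigenvalue \cite{Te2}, and for $\gamma>1$ when the circulation is small \cite{BB,BJ}. Global uniqueness is pointed out as an open problem in \cite{CYZ}. It needs a geometric hypothesis, because Schaeffer \cite{Sc} found several solutions in an hourglass domain.

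Convexity is the natural hypothesis, since it makes the Robin function strictly convex \cite{CF}. In convex domains, solutions with convex core were constructed for $\gamma=1$ in \cite{Ac,APP}, and a related spectral question for $\gamma>1$ was raised in \cite{BJWW}. For $\gamma=0$, Cao, Wang and Wang \cite{CWW} recently proved that a convex domain carries only finitely many energy-maximizing patches of a given area. If the domain is also smooth, they obtained uniqueness of the maximizer when the area is close to $0$ or to $|\Omega|$. Our first theorem treats all solutions and all scales.

\begin{theorem}\label{thm1}
Let $\Omega\subset\R^2$ be a bounded convex domain and $0\le\gamma\le1$. Let $\ep,\kappa>0$ be arbitrary, with $\ep^2\kappa<|\Omega|$ if $\gamma=0$. Then \eqref{main} has exactly one solution.
\end{theorem}

The condition for $\gamma=0$ only says that the patch does not fill the domain. The restriction $\gamma\le1$ cannot be removed, as part (iii) of the next result shows.

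\begin{theorem}\label{thm2}
Let $\gamma>1$, and let $\Omega\subset\R^2$ be a bounded convex domain.
\begin{itemize}
\item[(i)] For all $\ep,\mu>0$, the first two equations of \eqref{main} have exactly one nonzero solution $\psi$.
\item[(ii)] There is $m_0=m_0(\Omega,\gamma)$ such that \eqref{main} has exactly one vortex whenever $\kappa\ep^{-2/(\gamma-1)}>m_0$.
\item[(iii)] For every $\ep>0$ there are a rectangle $\Omega$ and a number $\kappa$ for which \eqref{main} has a solution with $\mu>0$ and another with $\mu<0$.
\end{itemize}
\end{theorem}

Both theorems rest on a description of arbitrary vortices.

\begin{theorem}\label{thm3}
Let $\gamma\ge0$. In a bounded convex domain, the stream function of any vortex has exactly one critical point, which is a non-degenerate maximum. All other interior level sets, including the boundary of the core, are closed convex curves of positive curvature.
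\end{theorem}

\begin{remark}
A solution of the localized one-vortex problem in \cite{CYZ} solves \eqref{main}, by the maximum principle. So for one vortex in a convex domain, our results remove the assumptions of \cite{CYZ} on the size and location of the core, and for $\gamma\le1$ also the smallness of $\ep$. We do not treat nonconvex domains or several flux constants. One case of \eqref{main} is left open: for $\gamma>1$ and $\kappa\ep^{-2/(\gamma-1)}\le m_0$, we do not know whether two solutions can both have $\mu>0$. By Theorem \ref{thm2}(i), this asks whether the circulation is a strictly monotone function of $\mu>0$.
\end{remark}

Let $E[\omega]=\frac12\int_\Omega\omega\G\omega\,dx$ be the kinetic energy. Uniqueness has the following dynamical consequence.

\begin{theorem}\label{thm4}
Let $\Omega$ be a bounded convex domain of class $C^{2,\beta}$, $0<\beta<1$. Let $\psi$ be the solution in Theorem \ref{thm1} or, if $\gamma>1$ and $\ep$ is small, the vortex in Theorem \ref{thm2}\,{\rm(ii)}. Then $\omega_\ep=-\Delta\psi$ is the only maximizer of $E$ among its rearrangements. Moreover, for $4/3<p<\infty$ and $\eta>0$ there is $\delta>0$ such that every energy-conserving solution $\omega\in L^\infty_{\rm loc}(\R;L^p(\Omega))$ of \eqref{vort} with $\|\omega(0)-\omega_\ep\|_{L^p}<\delta$ satisfies $\|\omega(t)-\omega_\ep\|_{L^p}<\eta$ for all $t$.
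\end{theorem}

The work closest to our method is the recent solution of Dancer's conjecture for the planar Lane--Emden equation (the case $\mu=0$, $\gamma>1$), by Chen, Luo, Peng, Zhong and Zhou \cite{CLPZZ} and by Bartolucci, Cosentino, Dutta and Thizy \cite{BCDT}. They compare a solution with the ground state of another convex domain having the same boundary flux measure. Following G\'alvez and Mira \cite{GM,Mi}, they match values and gradients by rescaling that ground state, and then compute a winding number. We take from these papers the comparison at equal flux and the matching of values and gradients. Continuation in the flux from a disk is used in \cite{CLPZZ}, and approximation on an annulus in \cite{BCDT}.

Three further ingredients are needed when $\mu>0$. First, rescaling changes $\mu$. We use instead a family of solutions with increasing boundary flux, built from a maximum principle for a Wronskian. Second, for $\gamma<1$ the free boundary could a priori have degenerate singular points, as in \cite{AW}. We therefore replace the winding number by an area identity for the stress potential, which needs no information about such points. Third, the non-degeneracy that \cite{CLPZZ,BCDT} obtain from Lin's theory of ground states \cite{Li} has to be proved here, and under the circulation constraint.

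Section 2 deals with the linearized equation, and Section 3 constructs the comparison solutions. Theorem \ref{thm3} is proved in Section 4, Theorems \ref{thm1} and \ref{thm2} in Section 5, and Theorem \ref{thm4} in Section 6. The Appendix contains the functional setting and some uniform estimates.

\section{The linearized equation}

After a dilation we may take $\ep=1$. Put $f(t)=t_+^\gamma$, $F(t)=t_+^{\gamma+1}/(\gamma+1)$ and $\alpha=(\gamma-1)/2$. With $u=\psi-\mu$, a vortex is a nonconstant solution of
\begin{equation}\label{eq}
-\Delta u=f(u)\ \text{ in }\Omega,\qquad u=-\mu<0\ \text{ on }\p\Omega .
\end{equation}
From now on $\Omega$ is bounded and convex. We have $u\in C(\bar\Omega)\cap W^{2,p}_{\rm loc}$ for all $p<\infty$, and $\{u<0\}$ is connected by the minimum principle. We write $M=\max u>0$ and $m=\int_\Omega f(u)$.

Let $q=|\nabla u|$ and $P=\frac12q^2+F(u)$. Where $q>0$, set
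\[
\nabla u=-q\nu,\qquad\nu=(\cos\theta,\sin\theta),\qquad\tau=(-\sin\theta,\cos\theta),\qquad\nabla\theta=k\tau+l\nu .
\]
Thus $k$ is the curvature of the level curves. The symmetry of $D^2u$ and \eqref{eq} give $\p_\tau q=ql$ and $\p_\nu q=f(u)-qk$. Hence
\begin{equation}\label{gradP}
\nabla P=-\operatorname{cof}(D^2u)\nabla u=q^2(l\tau-k\nu),\qquad \det D^2u=qkf(u)-q^2(k^2+l^2).
\end{equation}
In particular $\operatorname{div}(q^2\nabla\theta)=0$. By Schauder estimates, $\theta$ and $P$ are locally $C^{1,1/2}$ and $D^2u$ is locally bounded on $\{q>0\}$, even when $\gamma=0$. These bounds are locally uniform for bounded families of solutions with $q\ge c>0$. By \eqref{gradP}, the vector-valued form
\begin{equation}\label{Gamma}
d\Gamma=P\,dx-\nabla u\,du
\end{equation}
is closed. Its primitive $\Gamma\in C^1(\Omega;\R^2)$ is the \emph{stress potential} of $u$.

Suppose now that $q>0$ on $\{u=0\}$. Let $L=\Delta+V$ with $V=f'(u)$. For $\gamma=0$, $V$ is $q^{-1}$ times arc length on $\{u=0\}$. The functions
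\[
\p_1u,\qquad\p_2u,\qquad N=u+\alpha\,x\cdot\nabla u
\]
are locally Lipschitz solutions of $Lv=0$ with no common zero. If $n$ is a Lipschitz solution without zeros and $v\in H^1_{\rm loc}$ is any solution, then $w=v/n$ satisfies
\begin{equation}\label{quot}
\operatorname{div}(n^2\nabla w)=0 .
\end{equation}
So $w\in W^{2,p}_{\rm loc}$. By the similarity principle \cite{Ve}, $w$ is either constant or has isolated critical points of nonzero index. In particular, $L$ has the unique continuation property.

The Wronskian of a triple $\mathbf n$ of functions is $\det(\mathbf n,\p_1\mathbf n,\p_2\mathbf n)$. For the triple $(v,\p_1u,\p_2u)$ it equals
\begin{equation}\label{W}
W[v]=v\det D^2u+\nabla P\cdot\nabla v=q\,\nabla P\cdot\nabla(v/q),
\end{equation}
the last form being valid where $q>0$. It is continuous when $Lv=0$. Since $\nabla P\cdot\nabla u=kq^3$, we find
\[
W[x\cdot\nabla u]=kq^3,\qquad W[N]=(1+\alpha)kq^3+u\det D^2u .
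\]
The function $W[N]$ is the one used for $\gamma=0$ in \cite{ML} and, up to a factor, for $\gamma=1$ in \cite{APP}. We put
\[
W_*=kq^3+\frac{u_+}{1+\alpha}\det D^2u .
\]
Then $W[N]\ge(1+\alpha)W_*$, with equality on $\{u\ge0\}$.

\begin{definition}
A vortex is \emph{convex} if $q>0$ on $\{u\le0\}$ and $W_*>0$ in $\Omega$. It is a \emph{model} if, in addition, $\p\Omega$ is of class $C^{3,1/2}$ and has positive curvature.
\end{definition}

Let $u$ be convex. In the core, the matrix $D^2u-(1+\alpha)\nabla u\otimes\nabla u/u$ has negative trace and determinant $(1+\alpha)W_*/u>0$, so it is negative definite. Hence $k>0$ wherever $q>0$, and every critical point is a non-degenerate maximum. As $\Omega$ is connected, there is only one. So a convex vortex has the properties in Theorem \ref{thm3}.

Away from the maximum we use $t=u$ and $\theta$ as coordinates. Then $\p_t=(kq^3)^{-1}\nabla P\cdot\nabla$, and
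\begin{equation}\label{Pt}
P_t=q(k^2+l^2)/k>0,\qquad\text{so that}\qquad P\le F(M).
\end{equation}
The support functions $h=x\cdot\nu$ and $g=\Gamma\cdot\nu$ satisfy
\begin{equation}\label{supp}
h+h_{\theta\theta}=\frac1k,\qquad h_t=-\frac1q,\qquad g+g_{\theta\theta}=\rho:=\frac Pk,\qquad g_t=\frac q2-\frac{F(t)}q .
\end{equation}
For a model, we call $\rho(-\mu,\cdot)=q^2/(2k)$ the \emph{boundary flux}. For $t<0$, \eqref{gradP} and \eqref{Pt} give $\rho=(q^2+q_\theta^2)/(2q_t)$.

Consider a family of solutions with derivative $v$ at fixed $x$, and let a dot denote the derivative at fixed $(t,\theta)$. Write
\[
\phi=v/q,\qquad\sigma=W[v]/W_* .
\]
Then $\dot h=\phi$, and \eqref{W}, \eqref{supp} give
\begin{equation}\label{qdot}
\dot q/q=q\phi_t=W[v]/(kq^3),
\end{equation}
which equals $\sigma$ for $t\le0$. Differentiating the two expressions for $\rho$, we get for $t<0$
\begin{equation}\label{B}
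\frac{\dot\rho}\rho=\B v:=2\sigma+k(\phi+\phi_{\theta\theta})=\sigma+\frac{2qq_\theta}{q^2+q_\theta^2}\,\sigma_\theta-\frac q{q_t}\,\sigma_t .
\end{equation}
The last equality holds for every harmonic $v$, as one sees from the family $u+sv$.

We need a version of Hurwitz's theorem.

\begin{lemma}\label{hurwitz}
Let $\mathbf n_j$ be uniformly Lipschitz triples of solutions of linearized equations $L_jv=0$ near $x_0$, with nowhere vanishing Wronskians. Suppose $\mathbf n_j\to\mathbf n$ uniformly and $\mathbf n(x_0)\ne0$. Then the Wronskian of $\mathbf n$ is either nonzero at $x_0$ or identically zero near $x_0$.
\end{lemma}
\begin{proof}
Say $n^1(x_0)\neq0$, and put $w^a=n^a/n^1$ for $a=2,3$. The Wronskian is $(n^1)^3\det(\nabla w^2,\nabla w^3)$. By \eqref{quot}, $w^a_j\to w^a$ in $C^1$ near $x_0$. If the Wronskian vanishes at $x_0$, some nontrivial combination $w$ of $w^2,w^3$ has a critical point there. The same combination of $w_j^2,w_j^3$ has no critical points, so $x_0$ cannot be an isolated critical point of nonzero index. Therefore $w$ is constant.
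\end{proof}

\begin{lemma}\label{strong}
Let $u$ be convex. If $Lv=0$ and $W[v]\ge0$ in a connected open subset of $\Omega$, then $W[v]>0$ or $W[v]\equiv0$ there.
\end{lemma}
\begin{proof}
We show that the zero set of $W[v]$ is open. Near a zero where $q>0$, apply Lemma \ref{hurwitz} to $(v+N/j,\p_1u,\p_2u)$. If $W[v]$ vanishes at the maximum point $x_0$, then $v(x_0)=0$. Subtracting a combination of $\p_1u,\p_2u$, we may assume $\nabla v(x_0)=0$. Unless $v\equiv0$ near $x_0$, its leading Taylor term is a harmonic polynomial $H$ of degree $d\ge2$. Then $W[v]=(1-d)\det D^2u(x_0)H+O(|x-x_0|^{d+1})$ changes sign, a contradiction.
\end{proof}

\begin{proposition}\label{mp}
Let $u$ be a model and $Lv=0$, with $v$ of class $C^2$ up to $\p\Omega$ near the boundary. Then $\max_{\bar\Omega}|\sigma|\le\max_{\p\Omega}|\B v|$. If $\B v>0$ on $\p\Omega$, then $\sigma>0$ in $\bar\Omega$. If $\B v=0$ on $\p\Omega$, then $v\in{\rm span}\{\p_1u,\p_2u\}$.
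\end{proposition}
\begin{proof}
Suppose $S=\max\sigma\ge0$. We claim that $S$ is attained on $\p\Omega$. If it is attained at an interior point with $u<0$, apply Lemma \ref{strong} to $Sx\cdot\nabla u-v$ in $\{u<0\}$. If it is attained where $u\ge0$, apply the lemma to $SN/(1+\alpha)-v$ in $\Omega$. This gives $W[v]=SW[N]/(1+\alpha)\ge SW_*$, so $\sigma\equiv S$. The claim follows.

At a boundary maximum we have $\sigma_\theta=0$ and $\sigma_t\le0$, so $S\le\B v$ there by \eqref{B}. Applying this to $\pm v$ proves the first two assertions. If $\B v=0$, then $\sigma=0$. Hence $\phi_t=0$ and $\phi+\phi_{\theta\theta}=0$, that is, $\phi=c\cdot\nu$ and $v=-c\cdot\nabla u$.
\end{proof}

Finally we introduce the quadratic forms
\[
Q(v)=\int_\Omega|\nabla v|^2-Vv^2,\qquad \M(v)=Q(v)+\frac12\int_0^{2\pi}q^2(\phi^2+\phi_\theta^2)\Big|_{\p\Omega}d\theta .
\]
The second is defined for a model, on functions $v\in H^1(\Omega)$ with trace in $H^1(\p\Omega)$. On $\p\Omega$ we have $\p_\nu v=-kq\phi-q\sigma+kq_\theta\phi_\theta$ and $ds=d\theta/k$. Green's formula therefore gives
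\begin{equation}\label{green}
\M(v,\tilde v)=-\int_0^{2\pi}\rho\,(\B v)\,\tilde\phi\,d\theta\qquad\text{if }Lv=0 .
\end{equation}
For $v$ in the kernel of $\M$, the boundary equation and elliptic regularity show that $\phi\in C^{2,1/2}(\p\Omega)$. By Proposition \ref{mp}, the kernel is exactly ${\rm span}\{\p_1u,\p_2u\}$.

\section{The comparison solutions}

We begin with some a priori estimates. Let $\Phi=\int_0^{2\pi}\rho\,d\theta=\frac12\int_{\p\Omega}q^2ds$ be the total boundary flux.

\begin{lemma}\label{apriori}
For every model, with $c,C>0$ depending only on $\gamma$,
\begin{gather}
m\ge cM,\qquad\Phi\ge cM^{2+\alpha}e^{-C\mu/M},\label{low}\\
m^2\le2|\p\Omega|\,\Phi,\qquad\int_0^{2\pi}\rho h\Big|_{\p\Omega}d\theta=2\int_\Omega F(u)\le2Mm.\label{poh}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{Pt}, $u\ge M/2$ on a disk $D$ of radius $r_0=cM^{-\alpha}$ about the maximum point $x_0$. So $m\ge m':=|D|(M/2)^\gamma=c'M$. Let $\Psi$ map the unit disk conformally onto $\Omega$ with $\Psi(0)=x_0$. Put $R=|\Psi'(0)|$, and let $G$ be the Green function with pole $x_0$. We have $u+\mu\ge(M/2)^\gamma\G\mathbf 1_D$. The right side equals $m'G$ outside $D$ and is at least $\frac{m'}{2\pi}\ln(R/r_0)$ at $x_0$. Hence $R\le r_0e^{2\pi(M+\mu)/m'}$ and
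\[
2\Phi\ge m'^2\int_{\p\Omega}|\nabla G|^2ds=\frac{m'^2}{4\pi^2}\int_{|\zeta|=1}\frac{|d\zeta|}{|\Psi'|}\ge\frac{m'^2}{2\pi R}.
\]
This proves \eqref{low}. The estimates \eqref{poh} are the Cauchy--Schwarz inequality for $m=\int_{\p\Omega}q$ and the Pohozaev identity.
\end{proof}

Fix $\mu>0$. As $\Gamma$ is single valued, a boundary flux belongs to the convex cone
\[
\mathcal R=\Big\{\rho\in C^{1,1/2}(\mathbb S^1):\ \rho>0,\ \int_0^{2\pi}\rho\,\nu\,d\theta=0\Big\}.
\]

\begin{proposition}\label{mink}
There is a $C^1$ family of models $u_\rho$, $\rho\in\mathcal R$, such that $u_\rho$ has boundary value $-\mu$ and boundary flux $\rho$. For each of them, $\M$ has Morse index at most one. Moreover, $\min P\to\infty$ as $\min\rho\to\infty$.
\end{proposition}
The $C^1$ dependence is meant in the charts described in the Appendix.
\begin{proof}
\emph{Step 1: radial models.} Let $w_\gamma$ be the entire radial solution of $-\Delta w=f(w)$ with $w(0)=1$. Let $r_1$ be its zero and $m_1=\int f(w_\gamma)$. The radial vortices are $u=Mw_\gamma(M^\alpha x)$ on disks of radius $R$, where
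\begin{equation}\label{rad}
m=m_1M,\qquad R=r_1M^{-\alpha}e^{2\pi\mu/m},\qquad\rho=\frac{m^2}{8\pi^2R}.
\end{equation}
Thus $M\mapsto\rho$ is an increasing bijection of $(0,\infty)$. With $r=|x|$, in the core we have
\[
\frac{r^3W_*}{q}=r^2q^2+2r^2F(u)-\frac{ruq}{1+\alpha},\qquad
\frac d{dr}\frac{r^3W_*}q=2rF(u)+\frac{rq^2}{1+\alpha}>0 .
\]
So these vortices are models.

\emph{Step 2: local solvability.} We normalize translations by $\int h\nu\,d\theta=0$ on $\p\Omega$, and add an unknown $c\in\R^2$ by asking that the flux be $\rho+c\cdot\nu$. For $\rho\in\mathcal R$, any solution has $c=0$. By the Appendix, the linearized problem is Fredholm of index zero. An element of its kernel satisfies $Lv=0$ and $\rho\B v=c\cdot\nu$. Taking $\tilde v=c\cdot\nabla u$ in \eqref{green} gives $c=0$. Then $v=0$ by Proposition \ref{mp} and the normalization. The implicit function theorem applies, and the nearby solutions are models, because the defining inequalities are strict on $\bar\Omega$.

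\emph{Step 3: continuation.} Move along a segment in $\mathcal R$, on which $|\dot\rho/\rho|\le C$. We have $\sigma=\dot q/q$ on $\p\Omega$ and $\sigma=(1+\alpha)\dot M/M$ at the maximum point. By Proposition \ref{mp}, $M$ and $q|_{\p\Omega}$ stay between two positive constants, and so does the boundary curvature $q^2/(2\rho)$. The domains are thus uniformly $C^{1,1}$, and $u$ is bounded in $W^{2,p}$ for all $p$. By \eqref{Pt}, $u$ is harmonic in a collar of fixed width. Using Schauder estimates and $h+h_{\theta\theta}=2\rho/q^2$ in turn, we bound $q|_{\p\Omega}$ in $C^{2,1/2}$. So along a subsequence, $h$ converges in $C^{3,1/2}$ and the models converge to a vortex $u$ in a domain of positive curvature.

By \eqref{Pt}, $P\ge\min_{\p\Omega}P>0$ in the limit, so $q>0$ on $\{u\le0\}$. Near the boundary, $kq^3$ and $W[N]$ are positive. Apply Lemma \ref{hurwitz} to $(x\cdot\nabla u,\p_1u,\p_2u)$ in $\{u<0\}$, and to $(N,\p_1u,\p_2u)$ in $\Omega$. By connectedness, $W_*>0$ everywhere, so $u$ is a model.

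Hence every segment in $\mathcal R$ can be lifted. Since $\mathcal R$ is convex, the lifts from one radial model define the family $u_\rho$, which is radial for constant $\rho$. If $\rho$ is larger than a constant $\rho_0$, then Proposition \ref{mp} along the segment from $\rho_0$ to $\rho$ shows that $q$ on the boundary exceeds its value for $u_{\rho_0}$. That value is $m/(2\pi R)$, which tends to infinity with $\rho_0$. This proves the last assertion.

\emph{Step 4: the index.} We use Hilbert's continuity argument for Minkowski's quadratic inequality. The forms $\M$ are coercive up to compact terms, depend continuously on $\rho$, and have two-dimensional kernels. So their index is constant. We compute it at a radial model with $M$ so small that $N=-\mu-\alpha m/2\pi<0$ on the boundary. If $v=q\phi$ has mean zero on every circle, then $Lq=q/r^2$ and Wirtinger's inequality give
\[
\M(v)=\int_\Omega q^2\Big(|\nabla\phi|^2-\frac{\phi^2}{r^2}\Big)+\frac12\int_0^{2\pi}q^2(\phi_\theta^2-\phi^2)\Big|_{\p\Omega}d\theta\ge0 .
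\]
Since $W[N]>0$, the quotient $N/q$ is monotone, and $N$ has exactly one zero $r_*\in(0,R)$. On the boundary, $\p_\nu N=-q<0$. So for radial $v$ with $v(r_*)=0$,
\[
\M(v)\ge Q(v)=\int_\Omega N^2|\nabla(v/N)|^2+\int_{\p\Omega}v^2\,\frac{\p_\nu N}{N}\,ds\ge0 .
\]
The index is therefore at most one.
\end{proof}

Now let $\rho^*\in\mathcal R$. It is the radius of curvature of a closed convex curve, so $\rho^*=g^*+g^*_{\theta\theta}$ for some $g^*>0$. For $\lambda>0$ put
\begin{equation}\label{family}
g_\lambda=\lambda g^*+(\lambda-1)_+^2,\qquad\rho_\lambda=\lambda\rho^*+(\lambda-1)_+^2,\qquad u_\lambda=u_{\rho_\lambda}.
\end{equation}
We normalize the stress potential $\Gamma_\lambda$ of $u_\lambda$ by $g(-\mu,\cdot)=g_\lambda$. Dots now denote derivatives in $\lambda$. Proposition \ref{mp} and \eqref{qdot} give $\dot q>0$ and $\dot M>0$. By \eqref{supp},
\begin{equation}\label{gdot}
\dot g_t=P\dot q/q^2>0,\qquad\text{and hence}\qquad\dot g>0 .
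\end{equation}

\begin{lemma}\label{foliate}
Let $t\ge-\mu$ and $\xi\in\R^2$, with $\xi\neq0$ if $t\le0$. There is exactly one pair $(\lambda,y)$ with $u_\lambda(y)=t$ and $\nabla u_\lambda(y)=\xi$. The functions $\lambda(t,\xi)$ and $\X(t,\xi):=\Gamma_\lambda(y)$ extend continuously by zero to $[-\mu,0]\times\{0\}$. They are $C^1$ in $(t,\xi)$ for $t>0$, and $C^1$ in $(t,\theta,\frac12|\xi|^2+F(t))$ for $\xi=-|\xi|\nu(\theta)\ne0$.
\end{lemma}
\begin{proof}
By \eqref{low}, $M_\lambda\to0$ as $\lambda\to0$. By Proposition \ref{mink}, $\min P_\lambda\to\infty$ as $\lambda\to\infty$, and so $M_\lambda\to\infty$. This settles the case $\xi=0$. For fixed $(t,\theta)$, the function $q_\lambda(t,\theta)$ is defined and strictly increasing on the interval where $M_\lambda>t$. It tends to $0$ at the left end by \eqref{Pt}, and to $\infty$ at the right end. So $(\lambda,y)$ exists and is unique. The regularity follows from the inverse function theorem, since $\dot P>0$ and since $(\lambda,y)\mapsto(u_\lambda,\nabla u_\lambda)$ has Jacobian $W[\p_\lambda u_\lambda]>0$ in the core.

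We have $P_\lambda\ge\min_{\p\Omega_\lambda}P_\lambda$, and this minimum is positive and increasing in $\lambda$. Hence $\lambda\to0$ when $\frac12|\xi|^2+F(t)\to0$. Finally, $\Gamma_\lambda$ maps level curves to convex curves with support functions $g(t,\cdot)$. So \eqref{supp} gives
\[
|\Gamma_\lambda|\le\max g_\lambda+(M_\lambda+\mu)\sqrt{F(M_\lambda)}\to0\qquad\text{as }\lambda\to0.\qedhere
\]
\end{proof}

\section{The convexity of vortices}

Let $u$ be an arbitrary vortex, and let $Z=\{u\le0,\ \nabla u=0\}$. This compact set may be very irregular. Given a family \eqref{family}, we define
\[
b=\Gamma-\X(u,\nabla u).
\]
By Lemma \ref{foliate}, $b$ is continuous in $\Omega$ and $C^1$ outside $Z$. We write $\bar k,\bar l,\dot g,\dot q$ for the quantities of $u_\lambda$ at the point $y$ that matches $(u(x),\nabla u(x))$.

\begin{lemma}\label{jac}
Where $\nabla u\neq0$, we have
\begin{equation}\label{det}
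\det Db=-\frac{Pq\,\dot g}{\bar k\,\dot q}\,\big((k-\bar k)^2+(l-\bar l)^2\big)\le0 .
\end{equation}
If $\det Db=0$ at such a point, then $d\lambda=0$ and $dy=dx$ there.
\end{lemma}
\begin{proof}
Let $\sn=\nu\cdot dx$ and $\st=\tau\cdot dx$. By \eqref{gradP} and \eqref{Gamma},
\[
du=-q\sn,\quad d\theta=k\st+l\sn,\quad dP=q^2(l\st-k\sn),\quad d\Gamma=P\tau\st+(P-q^2)\nu\sn .
\]
For fixed $\lambda$, the same formulas hold for $u_\lambda$, with $\bar k,\bar l$ and forms $\bar\sn,\bar\st$. Put $A=k-\bar k$ and $B=l-\bar l$. Matching $t$ and $\theta$ gives
\[
\bar\sn=\sn,\qquad\bar\st=\st+\se,\qquad\text{where }\se=(A\st+B\sn)/\bar k .
\]
Matching $P$ and subtracting the potentials, we get
\[
\dot P\,d\lambda=q^2(B\st-A\sn-\bar l\se),\qquad db=-P\tau\se-\dot\Gamma\,d\lambda .
\]
Since $\nu\cdot\dot\Gamma=\dot g$ and $\dot P=q\dot q$, it follows that
\[
(\nu\cdot db)\wedge(\tau\cdot db)=P\dot g\,d\lambda\wedge\se=-\frac{Pq\,\dot g}{\bar k\,\dot q}(A^2+B^2)\,\sn\wedge\st .
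\]
This is \eqref{det}. If $A=B=0$, then $\se=0$ and $d\lambda=0$.
\end{proof}

The critical points outside $Z$ lie in the core, where they form a nowhere dense set. So $\det Db\le0$ throughout $\Omega\setminus Z$. Let $\mathcal A(c)=\frac12\oint c\times dc$ be the signed area enclosed by a closed curve $c$.

\begin{lemma}\label{inner}
Let $D\subset\Omega$ be a $C^1$ Jordan domain containing $Z$, and suppose $b$ is $C^1$ on $\bar D\setminus Z$. Then $\mathcal A(b|_{\p D})=-\int_{D\setminus Z}|\det Db|$.
\end{lemma}
\begin{proof}
On $Z$ we have $b=\Gamma$ and $D\Gamma=0$, so $b(Z)$ is a null set. Thus almost every point of the plane lies outside $b(Z\cup\p D)$ and is a regular value. The winding number of $b|_{\p D}$ about such a point is minus the number of its preimages. Integrate this equality and use the area formula.
\end{proof}

\begin{lemma}\label{outer}
Suppose $\p\Omega$ is of class $C^{3,1/2}$ with positive curvature. Let $u$ be harmonic in a collar of $\p\Omega$, with $u=-\mu$, $\p_\nu u<0$ and $q^2/(2k)=\rho^*$ on $\p\Omega$. Then $\mathcal A(b|_{\p\Omega})\ge0$.
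\end{lemma}
\begin{proof}
Adding a constant to $\Gamma$, we may assume $\Gamma=\Gamma_1(-\mu,\theta)$ on $\p\Omega$. Then $b=-\mathbf Y(\lambda(\theta),\theta)$, where $\mathbf Y(s,\theta)=(\Gamma_s-\Gamma_1)(-\mu,\theta)$. We have $\mathbf Y(1,\cdot)=0$, $\p_\theta\mathbf Y=(\rho_s-\rho_1)\tau$ and $\nu\cdot\p_s\mathbf Y=\dot g_s$. By Stokes' theorem,
\[
\mathcal A(b|_{\p\Omega})=\int_0^{2\pi}\!\!\int_1^{\lambda(\theta)}\dot g_s\,(\rho_s-\rho_1)\,ds\,d\theta .
\]
This is nonnegative, because $\rho_s-\rho_1$ has the sign of $s-1$.
\end{proof}

\begin{proposition}\label{convex}
Every vortex in a bounded convex domain is convex. For small $\eta>0$, its restriction to $\Omega_\eta=\{u>\eta-\mu\}$ is a translate of one of the models of Proposition \ref{mink}, with $\mu-\eta$ in place of $\mu$.
\end{proposition}
\begin{proof}
\emph{Step 1: positively curved boundary.} Suppose $\p\Omega$ is of class $C^{3,1/2}$ with positive curvature, and let $\rho^*=q^2/(2k)$ on $\p\Omega$. Lemmas \ref{inner} and \ref{outer} give $\det Db=0$ outside $Z$. By Lemma \ref{jac}, the continuous function $\lambda$ is locally constant on $\Omega\setminus Z=\{\lambda>0\}$. Hence it is constant and $Z$ is empty. Moreover $dy=dx$, so $u$ is a translate of $u_\lambda$.

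\emph{Step 2: approximation of a general boundary.} We will show that $k>0$ near $\p\Omega$. Step 1 then applies in $\Omega_\eta$ and completes the proof.

Let $\Psi$ map the unit disk conformally onto $\Omega$, and put $\Psi_n(\zeta)=\Psi((1-1/n)\zeta)$. We use the following facts about convex maps \cite{Po}. The image of $\Psi_n$ has an analytic boundary of positive curvature. On the unit circle, $1/\Psi_n'$ is uniformly bounded and converges a.e.\ to $1/\Psi'\ne0$. The outer normal to $\p\Omega$ is $\nu=\zeta\Psi'/|\Psi'|$ a.e.

The function $U=(u+\mu)\circ\Psi$ extends harmonically across the unit circle by reflection. Choose $r_0<1$ such that $U<\mu$ and $U_r<0$ for $r_0\le|\zeta|\le1$. Let $\tilde U$ be harmonic in this annulus and zero on the unit circle. The stress potential of $\tilde U\circ\Psi_n^{-1}-\mu$ is single valued exactly when
\[
T_n(\tilde U):=\int_{|\zeta|=1}\tilde U_r^2\,\frac{\zeta\Psi_n'}{|\Psi_n'|^2}\,|d\zeta|=0 .
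\]
The quadratic maps $T_n$ converge to the corresponding map $T$ for $\Psi$. We have $T(U)=0$, since the period of $d\Gamma$ vanishes on each smaller circle. Also, $DT(U)\tilde U=2\int U_r\tilde U_r\,\nu\,|\Psi'|^{-1}|d\zeta|$. This linear map is onto $\R^2$, because $\tilde U_r$ can be any trigonometric polynomial and the normals to $\p\Omega$ are not all parallel. So there are $U_n\to U$, in a fixed two-dimensional affine space, with $T_n(U_n)=0$.

Put $u_n=U_n\circ\Psi_n^{-1}-\mu$. Let $\Gamma^n$ be its stress potential and $\rho^n\in\mathcal R$ its boundary flux. The convex curve with radius of curvature $\rho^n$ has length $\int\rho^n\le C$. Its width in any unit direction $e$ is $\frac12\int\rho^n|e\cdot\nu|\ge c$. So it has a support function with $c\le g^n\le C$. We form the family \eqref{family} with $g^*=g^n$, and set
\[
b_n=\Gamma-\X_n(u,\nabla u),\qquad\tilde b_n=\Gamma^n-\X_n(u_n,\nabla u_n).
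\]

\emph{Step 3: passage to the limit.} Fix $r_2\in(r_0,1)$. Lemma \ref{jac} is local, so it applies to $u_n$. Together with Lemma \ref{outer} and Stokes' theorem on $r_2\le|\zeta|\le1$, it gives
\[
\mathcal A\big(\tilde b_n\circ\Psi_n|_{|\zeta|=r_2}\big)\ge0 .
\]
By Lemma \ref{unif}, the curves $\tilde b_n\circ\Psi_n$ and $b_n\circ\Psi$ on $|\zeta|=r_2$ are uniformly Lipschitz, and their difference tends to zero uniformly, up to additive constants. So their signed areas differ by $o(1)$. Lemma \ref{inner} now shows that $\int|\det Db_n|\to0$ over $\Psi(\{r_0<|\zeta|<r_2\})$. By \eqref{det} and Lemma \ref{unif}, $k-\bar k_n\to0$ in $L^2$ on this set, while $\bar k_n\ge c>0$. Hence $k>0$ there. As $r_2$ is arbitrary, the proof is complete.
\end{proof}

{\bf Proof of Theorem \ref{thm3}:} By Proposition \ref{convex}, the vortex is convex. We saw in Section 2 that convex vortices have the stated properties.\qed

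\section{The proof of uniqueness}

We first prove non-degeneracy. For a vortex $u$, let $\Lambda_1<\Lambda_2\le\cdots$ be the Dirichlet eigenvalues of $-L$, and put
\[
\mathcal D=\mu m-2\alpha(2+\alpha)\int_\Omega F(u).
\]
Note that $\mathcal D>0$ whenever $\gamma\le1$.

\begin{proposition}\label{nondeg}
Let $u$ be a vortex in a bounded convex domain.
\begin{itemize}
\item[(a)] We have $\Lambda_2>0$.
\item[(b)] If $\mathcal D>0$, then no nonzero $v\in H^1_0(\Omega)\oplus\R$ satisfies $Lv=0$ and $\int_\Omega Vv=0$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\M_\eta$ be the form $\M$ on $\Omega_\eta$. By Propositions \ref{mink} and \ref{convex}, it is not negative definite on any two-dimensional space.

(a) Testing with compactly supported functions gives $\Lambda_2\ge0$. Suppose $\Lambda_2=0$, and let $v_1,v$ be the first two eigenfunctions. Take a smooth function $\phi(\theta)$, and let $z=\chi q\phi(\theta)$, where the cutoff $\chi$ equals $1$ near $\p\Omega$ and is supported in $\{u<0\}$. Since $u\in H^2(\Omega)$ \cite{Gr}, we have $z\in H^1(\Omega)$. Since $q$ is bounded, the boundary term in $\M_\eta(z)$ is at most a constant $C$ independent of $\eta$.

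We claim that $Q(v,z)=0$. Otherwise, for small $\delta$ of the appropriate sign, the form
\[
(a_1,a_2)\mapsto Q\big(a_1v_1+a_2(v+\delta z)\big)+C\delta^2a_2^2
\]
is negative definite. Indeed, its diagonal entries are $Q(v_1)<0$ and $2\delta Q(v,z)+O(\delta^2)$, and the other entry is $O(\delta)$. Approximating $v_1,v$ by compactly supported functions and letting $\eta\to0$, we contradict the property of $\M_\eta$.

With $\Psi$ as in Section 4, the function $v\circ\Psi$ extends harmonically across the unit circle. Its radial derivative $j$ on the circle is analytic, and $j\not\equiv0$ by unique continuation. The claim says that
\[
\int_{|\zeta|=1}q\,\phi(\theta)\,j\,|d\zeta|=0\qquad\text{for every }\phi .
\]
Here $q=|U_r|/|\Psi'|>0$ a.e., and $\theta$ is the normal angle of $\p\Omega$, which is monotone and has at least three essential values. Choosing three functions $\phi\ge0$ supported in disjoint arcs about these values, we see that $j$ changes sign at least three times, hence at least four times. By the Jordan curve theorem, $v$ has at least three nodal domains. This contradicts Courant's theorem, whose proof applies because $L$ has the unique continuation property.

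(b) We first compute on a model. On the boundary,
\[
N=-\mu-\alpha qh,\qquad-\p_\nu N=(1+\alpha)q+\alpha k(h_\theta q_\theta-hq),\qquad\int_{\p\Omega}\p_\nu N=-m .
\]
An integration by parts in $\theta$ and \eqref{poh} give
\[
Q(N)=\int_{\p\Omega}N\p_\nu N=\mu m+2\alpha(2+\alpha)\int_\Omega F(u)-\frac{\alpha^2}2\int_0^{2\pi}q^2(h^2+h_\theta^2)\,d\theta .
\]
Let $v$ have the constant boundary value $c$. Then $Q(v,N)=-cm$, and $v+cN/\mu$ has boundary value $-c\alpha qh/\mu$. Therefore
\begin{equation}\label{key}
\M(v+cN/\mu)=Q(v)-c^2\mathcal D/\mu^2 .
\end{equation}
For a general vortex, apply \eqref{key} in $\Omega_\eta$ to functions that are constant near $\p\Omega$, and let $\eta\to0$. By density, the right side of \eqref{key} is not negative definite on any two-dimensional subspace of $H_0^1(\Omega)\oplus\R$.

Now let $v\neq0$ be as in (b), with boundary value $c$. Then $Q(v,\cdot)=0$ on $H^1_0(\Omega)\oplus\R$. At $a_1+a_2v$, the right side of \eqref{key} equals
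\[
-a_1^2\int_\Omega V-(a_1+a_2c)^2\,\mathcal D/\mu^2 ,
\]
which is negative definite unless $c=0$. So $v\in H^1_0(\Omega)$. By (a) it is a first eigenfunction, and then $\int Vv\ne0$, a contradiction.
\end{proof}

Existence comes from a classical variational problem \cite{BB,Tu}. For $\gamma>0$, we maximize
\begin{equation}\label{J}
J[\omega]=E[\omega]-\frac\gamma{\gamma+1}\int_\Omega\omega^{1+1/\gamma}\qquad\text{subject to}\quad\omega\ge0,\quad\int_\Omega\omega=m .
\end{equation}
For $\gamma=0$ and $m<|\Omega|$, we take $J=E$ and add the constraint $\omega\le1$. Since $E[\omega]\le C_r\|\omega\|_{L^r}^2$ for every $r>1$, interpolation and the direct method give a maximizer. Every maximizer satisfies $\omega=f(\G\omega-\mu)$ for some $\mu\in\R$, and so solves \eqref{main}. For $\gamma=0$ this follows from the bathtub principle and the fact that $\Delta\psi=0$ a.e.\ on a level set of $\psi$.

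We will deform $\Omega$ through the increasing family $\Omega^s=(1-s)\Omega+sD$, $0\le s\le1$, where $D\supset\Omega$ is a disk. Let $\mathcal V_s$ be the set of vortices in $\Omega^s$ with a given value of $m$, or with a given value of $\mu$. Suppose that the union of the $\mathcal V_s$ is compact and that the corresponding linearized problems have trivial kernel. By the implicit function theorem (see the Appendix), $\#\mathcal V_s$ is then finite and independent of $s$. The finite set $\mathcal V_1$ is invariant under rotations, so it consists of radial vortices. It remains only to count these by \eqref{rad}. Note also that \eqref{low} and \eqref{poh} can be applied to any vortex, by working in $\Omega_\eta$.

\medskip
{\bf Proof of Theorem \ref{thm1}:} Existence was shown above. Suppose first that there is a vortex $u$ with circulation $m$, and let $K$ be its core. We claim that any nonconstant solution $u'$ in a domain $\Omega'\supset\Omega$ with $\mu'\le0$ has circulation $m'>m$. Indeed, $u'>0$ in $\Omega'$. If $a=\max_{\bar K}u/u'\ge1$, then
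\[
-\Delta(au'-u)\ge f(au')-f(u)\ge0\quad\text{in }K,
\]
because $\gamma\le1$. But $au'-u$ vanishes at an interior point and is positive on $\p K$, which is impossible. So $u<u'$ on $K$, and $m'>m$.

In particular, all solutions in $\Omega$ with circulation $m$ are vortices. Let $\mathcal V_s$ be the set of vortices in $\Omega^s$ with circulation $m$. By \eqref{low} and \eqref{Pt}, $M$, $\nabla u$ and $\mu$ are bounded on these sets. Any sequence in their union thus has a subsequence converging to a solution with circulation $m$ and $\mu\ge0$. For $\gamma=0$ we use here again that $\Delta u=0$ a.e.\ on $\{u=0\}$. The claim excludes $\mu=0$, so the union is compact. Proposition \ref{nondeg}(b) gives non-degeneracy. By \eqref{rad}, $m$ determines a radial vortex in $D$. Hence $\#\mathcal V_0=1$.

Suppose now that there is no vortex with circulation $m$. Then $\gamma>0$, since for $\gamma=0$ the inequality $\mu\le0$ would give $m=|\Omega|$. Let $u_1,u_2$ be solutions with $\mu_2\le\mu_1\le0$. If $\mu_2<0$, the argument above excludes $\max_{\bar\Omega}u_1/u_2>1$. So $u_1\le u_2$, and equality of the circulations gives $u_1=u_2$. If $\mu_1=\mu_2=0$, we use the uniqueness of the positive solution of $-\Delta u=u^\gamma$ in $H_0^1(\Omega)$ for $\gamma<1$ \cite{BO}, and the simplicity of the first eigenvalue for $\gamma=1$.\qed

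\medskip
{\bf Proof of Theorem \ref{thm2}:} Dividing $\psi$ and $\mu$ by $\ep^{2/(\gamma-1)}$, we reduce to $\ep=1$ in the same domain, with $m=\kappa\ep^{-2/(\gamma-1)}$.

(i) Put the origin in $\Omega$. Then $h\ge c$ on $\p\Omega^s$, and \eqref{poh} gives $\Phi\le CMm$ and $m^2\le C\Phi$. Together with \eqref{low} and \eqref{Pt}, this shows that every vortex in $\Omega^s$ satisfies
\begin{equation}\label{super}
cM\le m\le CM,\qquad M^\alpha\le Ce^{C\mu/M},\qquad\mu\le CM^{1+\alpha},
\end{equation}
with constants depending only on $\Omega$, $D$ and $\gamma$. Since $\alpha>0$, the vortices with given $\mu$ form a compact set. We have $Q(u_+)=(1-\gamma)\int u_+^{\gamma+1}<0$, so $\Lambda_1<0<\Lambda_2$ and they are non-degenerate. By \eqref{rad}, $R$ decreases from $\infty$ to $0$ as $M$ increases. So there is exactly one radial vortex in $D$, and $\#\mathcal V_0=1$.

(ii) By (i) and non-degeneracy, the circulation is a $C^1$ function $m(\mu)$ of $\mu>0$. As $\mu\to\infty$, \eqref{super} gives $M\to\infty$, $m\to\infty$ and $\mu/M\to\infty$. Hence $\mathcal D\ge m\big(\mu-2\alpha(2+\alpha)M\big)>0$ for all $\mu$ larger than some $\mu_0$. Applying Proposition \ref{nondeg}(b) to $v=\p_\mu u$, we get $m'(\mu)=\int Vv\neq0$ for these $\mu$. So $m(\mu)$ increases strictly to infinity on $[\mu_0,\infty)$. By \eqref{super}, $m_0=\sup_{(0,\mu_0]}m$ is finite, and every larger value is taken exactly once.

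(iii) At any solution,
\begin{equation}\label{value}
J=\frac12\mu m-\alpha\int_\Omega F(u),
\end{equation}
so $J>0$ implies $\mu>0$. Let $\Omega=(-\ell,\ell)\times(-1,1)$ with $\ell\ge1$. Fix a bounded density $\omega_0\ge0$ of mass one supported in $(-1,1)^2$. The energy increases with the domain, and $1+1/\gamma<2$. So we can fix $m$, independent of $\ell$, with $J[m\omega_0]>0$. A maximizer of \eqref{J} is then a vortex.

On the other hand, $\G1\le1/2$. So there is $c_0>0$, independent of $\ell$, such that $u\mapsto c+\G u^\gamma$ is a contraction of $\{c\le u\le2c\}$ for $0<c\le c_0$. Its fixed point is a solution with $\mu=-c$. The circulation depends continuously on $c$ and lies between $4\ell c^\gamma$ and $4\ell(2c)^\gamma$. If $4\ell c_0^\gamma>m$, it equals $m$ for some $c$.\qed

\section{The nonlinear stability}

We use Burton's criterion \cite{Bu}, in the form recorded in \cite[Section 5]{CYZ}.

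\begin{proposition}\label{burton}
Let $\Omega$ be a bounded simply connected domain of class $C^{2,\beta}$, and let $4/3<p<\infty$. If $\bar\omega\in L^p(\Omega)$ is a strict local maximizer of $E$ among its rearrangements, with respect to the $L^p$ norm, then $\bar\omega$ is stable in the sense of Theorem \ref{thm4}.
\end{proposition}

{\bf Proof of Theorem \ref{thm4}:} We normalize $\ep=1$ as in Section 5. Every maximizer of \eqref{J} solves \eqref{main}. If $\gamma>1$ and $m$ is large, the maximum is positive, so every maximizer is a vortex by \eqref{value}. By Theorem \ref{thm1} or Theorem \ref{thm2}(ii), $\omega_\ep$ is therefore the only maximizer of $J$. Its rearrangements are admissible, and $J-E$ is constant on them. Hence $\omega_\ep$ is the only maximizer of $E$ among its rearrangements, and Proposition \ref{burton} applies.\qed

\appendix
\section{Variations and estimates for the comparison solutions}

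\subsection*{The functional setting}
For $\gamma\le1$ the function $f$ is not $C^1$, so we use charts that keep the free boundary fixed. Let $u$ be a convex vortex. Choose a smooth field $Y$ with $Y\cdot\nabla u>0$ in a neighborhood of $\{u=0\}$. Choose a cutoff $0\le\chi\le1$ supported there and equal to $1$ near $\{u=0\}$. For $w$ small in $W^{2,4}$, put
\[
\Theta={\rm id}-\chi wY,\qquad\tilde u=\big(u+(1-\chi)w\big)\circ\Theta^{-1},\qquad e=1-\chi+\chi Y\cdot\nabla u>0 .
\]
Since $e>0$, every function close to $u$ in $W^{2,4}$ has this form for a unique small $w$. Near the free boundary, $f(\tilde u)\circ\Theta=f(u)$ does not depend on $w$. Hence $w\mapsto(\Delta\tilde u+f(\tilde u))\circ\Theta$ is smooth from $W^{2,4}$ to $L^4$, for every $\gamma\ge0$. Its derivative at $0$ is $Lv$, where $v=ew$ is the variation of $\tilde u$ at fixed $x$. The function $e$ is Lipschitz, and $Le$ is bounded because $L\p_iu=0$. So $L(ew)$ equals $e\Delta w$ plus lower order terms with bounded coefficients.

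In Section 5 we first pull back to the unit disk by normalized conformal maps $\Psi^s$ onto $\Omega^s$. The equation becomes $-\Delta u=|(\Psi^s)'|^2f(u)$. The weight matters only on a compact subset of the disk, where it depends continuously on $s$ together with all its derivatives. We take $w=0$ on the circle when $\mu$ is given. When $m$ is given, we let $w$ be constant on the circle and add the equation $-\oint\p_r\tilde u=m$. In both cases the linearization is Fredholm of index zero, and its kernel is the one studied in Proposition \ref{nondeg}.

In Section 3 the boundary moves as well. For $\tilde h$ close to $h$ in $C^{3,1/2}$, we add to $\Theta$ a $C^{2,1/2}$ field that is supported in a collar of $\p\Omega$, is linear in $\tilde h-h$, and carries $h\nu+h_\theta\tau$ to $\tilde h\nu+\tilde h_\theta\tau$. Let $\chi_0$ be a cutoff equal to $1$ on that collar and supported in $\{u<0\}\cup\p\Omega$. We require $w=0$ on $\p\Omega$ and $\chi_0w\in C^{2,1/2}$. The equation then takes values in the space of $z\in L^4$ with $\chi_0z\in C^{1/2}$, and the flux $\frac12\tilde q^2(\tilde h+\tilde h_{\theta\theta})$ lies in $C^{1,1/2}$. Both are smooth functions of $(w,\tilde h)$. Their derivatives are $Lv$ and $\rho\B v$, where $v=q\phi$ on $\p\Omega$ and $\phi$ is the variation of $\tilde h$.

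The map $\phi\mapsto q\phi$ is compact from $C^{3,1/2}$ to $C^{2,1/2}$. So in the variables $(v,\phi)$ the linearization is triangular up to compact terms, with the Dirichlet Laplacian and $\frac12q^2\p_\theta^2$ on the diagonal. It is therefore Fredholm of index zero.

Along a $C^1$ family of solutions in these charts, $u\circ\Theta$ and $\nabla u\circ\Theta$ are $C^1$ in the parameter. By the estimates after \eqref{gradP}, $\nabla\theta$ and $\nabla P$ vary continuously. Consequently $W_*$ and the pulled-back forms $\M$ vary continuously. Also $P$ and $\Gamma$ are jointly $C^1$ in $(t,\theta)$ and the parameter, and \eqref{qdot} extends to $t=0$ by continuity.

\subsection*{Uniform estimates}
The following lemma was used in Proposition \ref{convex}.

\begin{lemma}\label{unif}
Let $0<c_1\le g^*\le C_1$, and let $\mathcal K\subset(-\mu,0)\times(\R^2\setminus\{0\})$ be compact. Then on $\mathcal K$ the family \eqref{family} satisfies
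\[
c\le\bar k\le C,\qquad\dot g\ge c\,\dot q,\qquad|D\X|\le C,
\]
where $c,C>0$ depend only on $\gamma,\mu,c_1,C_1$ and $\mathcal K$.
\end{lemma}
\begin{proof}
Consider a model $u_\lambda$ whose value and gradient at some point lie in $\mathcal K$. We omit the bars. Since $\rho_\lambda\ge(\lambda-1)_+^2$, Proposition \ref{mink} gives $\lambda\le C$. Then $\Phi=\int g_\lambda\le C$, and $M\le C$ by \eqref{low}. By \eqref{Pt} and \eqref{low}, $M\ge c$ and $m\ge c$. Next, $\int\rho h=\int g_\lambda/k\ge|\p\Omega|\min g_\lambda$ on the boundary. So \eqref{poh} gives
\[
m^2\le8\pi\,\frac{\max g_\lambda}{\min g_\lambda}\,Mm,\qquad\text{and hence}\qquad m\le C .
\]

The function $u$ and its harmonic conjugate map $\{u<0\}$ conformally onto the cylinder $(-\mu,0)\times\R/m\mathbb Z$. In these coordinates, $\ln q$ has gradient $(k/q,l/q)$. Here $k/q$ is positive and harmonic with mean $2\pi/m$ on each circle, and $l/q$ is a conjugate of it with mean zero. We work on a compact range of levels slightly larger than that of $\mathcal K$. By Harnack's inequality, $q$ and $k$ lie between positive constants there, and $q,k,l$ have bounded derivatives.

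Let $v=\p_\lambda u_\lambda$. In the local anticonformal coordinate $\xi=\nabla u$, we have $W[v]/\det D^2u=v-\xi\cdot\nabla_\xi v$. So this quotient is a negative harmonic function. By Harnack's inequality again, $\sigma=\dot q/q$ is comparable to a number $\sigma_0>0$, and its derivatives are $O(\sigma_0)$. Integrating \eqref{gdot} from a slightly lower level gives $\dot g\ge c\sigma_0$. By \eqref{supp} and \eqref{B}, $\dot g+\dot g_{\theta\theta}=O(\sigma_0)$. So on each level, $\dot g=a\cdot\nu+O(\sigma_0)$ in $C^1$, and $\dot g>0$ forces $|a|\le C\sigma_0$. Thus $\dot\Gamma=\dot g\nu+\dot g_\theta\tau$ satisfies $|\dot\Gamma|\le C\dot q$. The derivatives of $\Gamma$ and $q$ in $(t,\theta)$ at fixed $\lambda$ are bounded, so $|D\X|\le C$.
\end{proof}

\end{document}
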